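\documentclass[10pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{Theorem}{Theorem}
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Proposition}[Lemma]{Proposition}
\newenvironment{Hypothesis}[1]{\begin{trivlist}\item[]{\bf Hypothesis #1 }\em}{\end{trivlist}}
\numberwithin{equation}{section}
\renewcommand{\labelenumi}{(\roman{enumi})}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\D}{\mathbb{B}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\Nl}{\mathcal{N}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\rmO}{\mathrm{O}}
\newcommand{\rmd}{\mathrm{d}}
\newcommand{\rme}{\mathrm{e}}
\newcommand{\rmi}{\mathrm{i}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}

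\begin{document}

\begin{center}
{\LARGE\bf Bifurcation to dislocations in isotropic pattern-forming systems}\\[0.15in]
Claude. Autonomous unpublished manuscript
\end{center}

\begin{abstract}
\noindent
We prove that the isotropic Swift--Hohenberg equation in the plane has an isolated stationary dislocation for all parameter values slightly above onset. The solution approaches straight stripes with a single wave vector at infinity, its phase winds an odd number of times around the core, and it is spectrally stable. The result extends to nonlocally coupled equations whose kernels have finite second moments. Earlier existence results for dislocations used center manifolds and concerned anisotropic equations in a strip. We instead divide the symbol of the linear part by local operators attached to the harmonics of the stripes. The quotients are bounded Fourier multipliers. With their help, the divergent energy becomes a coercive quadratic form in two residuals, which we minimize under a topological constraint.
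\end{abstract}

\section{Introduction}\label{s:1}

Stripes that form in a large homogeneous medium are rarely perfect. Their most common imperfection is the dislocation, a place where a stripe ends and its neighbors close up around it. Dislocations are seen in convection rolls, in smectics, and in lamellar phases of polymers, and their motion is one of the main ways in which such patterns adjust their wavelength \cite{CH}. It is natural to ask whether the standard models possess exact solutions that describe a single such defect.

The prototype is the stationary Swift--Hohenberg equation
\begin{equation}\label{e:sh}
(1+\Delta)^2u=\mu u-u^3,\qquad x\in\R^2,\quad 0<\mu\ll1 .
\end{equation}
We treat it as a member of the class of nonlocally coupled equations
\begin{equation}\label{e:main}
\cL u=\Nl(u;\mu),\qquad \cL u=\Delta^2u+b\Delta u+cu+\K*u,
\end{equation}
with real constants $b,c$ and a real convolution kernel $\K$. We look for solutions that resemble stripes outside of a bounded set, with a phase that does not return to its initial value along a loop around that set.

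Section \ref{s:mot} reviews what is known. Assumptions and the main result are stated in Sections \ref{s:set} and \ref{s:res}.

\subsection{Motivation}\label{s:mot}

\paragraph{Dislocations in striped phases.}
The formal theory goes back to \cite{SZ,PZM}. It predicts that a dislocation in a gradient system travels along the stripes unless the surrounding wavenumber is the one that minimizes the energy. At that wavenumber, stripes resist bending only at fourth order. A stationary dislocation then deforms the pattern in a parabolic region, within which the phase is self-similar and satisfies a nonlinear equation at all distances \cite{MN,BM}. Point defects have also been studied variationally in the regularized phase-diffusion equation, which is a formal approximation to \eqref{e:sh}; see \cite{EV}.

\paragraph{Existence results --- spatial dynamics.}
Most rigorous constructions of defects treat one spatial variable as time and reduce to a center manifold. This yields grain boundaries in \eqref{e:sh} \cite{HSgb,SW}, radially symmetric patterns \cite{Srad}, and, recently, moving pattern interfaces in general directions \cite{HJ}. The result closest to ours is due to Haragus and Scheel \cite{HSd}. They consider an \emph{anisotropic} Swift--Hohenberg equation in an infinite strip and find dislocations as heteroclinic orbits between stripes with different wavenumbers. In the plane, these are periodic arrays of defects. Computer-assisted proofs reach fully two-dimensional solutions that decay to a constant state \cite{CLN}; see \cite{BHL} for a survey. An isolated dislocation is neither periodic in some direction, nor radial, nor decaying. To our knowledge, its existence in \eqref{e:sh} has remained open.

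\paragraph{Beyond spatial dynamics --- Fourier multipliers.}
Scheel and Tao \cite{ST} showed how to construct spikes in nonlocally coupled systems without center manifolds. They write the linear part as its local long-wavelength approximation times a Fourier multiplier, note that second moments of the kernel suffice to bound this multiplier, and precondition the equation so that an iteration closes. We take this idea from their work. In our setting, the long waves are modulations of the harmonics of the stripe pattern, so we factor the symbol at all pairs of harmonics simultaneously.

Their last step, a Newton iteration near a nondegenerate ground state, is not available here. The amplitude equation for isotropic stripes is not elliptic, and no nondegenerate dislocation is known for it. We therefore apply the factorization to the energy, minimize, and use one preconditioned iteration step to show that the minimizer solves the equation.

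\subsection{Setup --- isotropic linear coupling and the onset of stripes}\label{s:set}

\paragraph{Isotropic linear coupling.}
For radial $\K$, the symbol of $\cL$ is a function of $s=|\xi|^2$, which we denote by
\[
m(s)=s^2-bs+c+\widehat\K(s).
\]

\begin{Hypothesis}{(L)} The linear part satisfies:
\begin{enumerate}
\item \emph{localization:} $(1+|x|^2)\K\in L^1(\R^2)$;
\item \emph{isotropy:} $\K$ is radial;
\item \emph{critical circle:} $m(1)=0$ and $m''(1)>0$;
\item \emph{stability of other wavenumbers:} $m(s)>0$ for all $s\ge0$, $s\neq1$.
\end{enumerate}
\end{Hypothesis}

By (i), $\widehat\K$ is bounded and continuous on $[0,\infty)$ and of class $C^2$ on $(0,\infty)$. Its first two derivatives are bounded on $[\frac14,\infty)$.

\paragraph{Supercritical onset.}
\begin{Hypothesis}{(N)} The nonlinearity satisfies:
\begin{enumerate}
\item \emph{smoothness and symmetry:} $\Nl$ is real analytic near $(0;0)$ and odd in $u$;
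\item \emph{supercriticality:} $\Nl(u;\mu)=\mu u-u^3+\rmO(|\mu||u|^3+|u|^5)$.
\end{enumerate}
\end{Hypothesis}

Equation \eqref{e:sh} satisfies both hypotheses, with $m(s)=(1-s)^2$. We set $W(u)=-\int_0^u\Nl(w;\mu)\,\rmd w$. The energy $\frac12\langle\cL u,u\rangle+\int W(u)$ is not finite on stripes. Its increment under a compactly supported perturbation $\varphi$ is well defined, and equals
\begin{equation}\label{e:incr}
I(u;\varphi)=\langle\cL u-\Nl(u;\mu),\varphi\rangle+\tfrac12\langle\cL\varphi,\varphi\rangle+\int\big(W(u+\varphi)-W(u)-W'(u)\varphi\big)\,\rmd x .
\end{equation}

\subsection{Bifurcation of dislocations --- main result}\label{s:res}

\begin{Theorem}[bifurcation of dislocations]\label{t:main}
Assume Hypotheses (L) and (N). There exist $\mu_0,r_1,C>0$ such that the following holds for every $0<\mu<\mu_0$. Equation \eqref{e:main} has a stripe solution $u_\mathrm{p}(kx_1)$, with $u_\mathrm{p}$ even and $2\pi$-periodic,
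\[
u_\mathrm{p}(\theta)=\sqrt{4\mu/3}\,\cos\theta+\rmO(\mu^{3/2}),\qquad k=1+\rmO(\mu^2),
\]
and a smooth solution $u_*$, with $\|u_*\|_{C^2(\R^2)}\le C\mu^{5/16}$, that has the following properties.
\begin{itemize}
\item \emph{Far field:} there is a smooth phase $\theta:\{|x|>t_0\}\to\R/2\pi\Z$, for some $t_0>0$, such that
\[
\nabla\theta(x)\to(k,0),\qquad \sup_{|y|\le1}\big|u_*(x+y)-u_\mathrm{p}(\theta(x)+ky_1)\big|\to0,\qquad\text{as }|x|\to\infty .
\]
\item \emph{Topological charge:} the Burgers number $d=\frac1{2\pi}\oint_{|x|=t}\rmd\theta$, $t>t_0$, is an odd integer. In particular, $d\neq0$.
\item \emph{Stability:} $I(u_*;\varphi)\ge0$ for all $\varphi\in C_c^\infty(\R^2)$ with $\|\varphi\|_{C^2}\le r_1$. The $L^2$-spectrum of $-\cL+\partial_u\Nl(u_*;\mu)$ is contained in $(-\infty,0]$.
\end{itemize}
\end{Theorem}

The integer $|d|$ is the net number of stripes that end in the core. We do not prove that $|d|=1$, although we expect this. We also make no claim about uniqueness or continuous dependence on $\mu$. The wavenumber $k$ is determined by \eqref{e:stress} below, which says that the mean energy of the stripes is stationary under dilation, as predicted in \cite{PZM}.

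The proof runs as follows. A substitution $u=\Phi(v)$ turns the stripes into exact cosines of amplitude $a$. These are characterized by the vanishing of two residuals,
\begin{equation}\label{e:res}
z=\Delta v+k^2v,\qquad \rho=|\nabla v|^2+k^2(v^2-a^2).
\end{equation}
After factoring the symbol, the energy equals, up to a constant density and a divergence, a quadratic form that is comparable to $\|z\|_{L^2}^2+\|\rho\|_{H^1}^2$. This identity is exact. That matters, since any error per unit area would outweigh the energy of a single defect. Because bending is soft, there are configurations with $d=1$ on which the form is finite, and we minimize among configurations with odd charge.

Several tools are borrowed. Making an energy density nonnegative by subtracting a divergence is classical for one-dimensional second-order problems \cite{LM} and for the eikonal energy \cite{JK}. The covering of defects by finitely many discs follows \cite{BBH}. The preconditioned step is a convex splitting in the sense of \cite{Eyre}. The far-field argument uses the entropies of \cite{JK} together with a difference estimate of the kind found in \cite{LP}.

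\paragraph{Outline.}
Section \ref{s:2} contains the change of variables, the factorization, and the energy identity. In Section \ref{s:3} we minimize, show that the minimizer is a solution, and determine its far field. Examples are given in Section \ref{s:app} and open questions in Section \ref{s:d}.

\paragraph{Notation.}
We write $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$ for the norm and pairing of $L^2(\R^2)$, $\D_t(x)$ for discs, and $p^\perp=(-p_2,p_1)$. The norm in $W^{2,\infty}$ is the maximum of the suprema of $|v|$, $|\nabla v|$, $|D^2v|$. For a power series $f=\sum f_lv^l$ we set $\|f\|_r=\sum|f_l|r^l$. Divided differences of $m$ are denoted by $m[\cdot,\cdot]$ and $m[\cdot,\cdot,\cdot]$, with the usual meaning at repeated nodes. We fix $\zeta\in C_c^\infty(\D_2(0),[0,1])$ with $\zeta=1$ on $\D_1(0)$ and put $\zeta_t=\zeta(\cdot/t)$. Note that $\|\nabla\zeta_t\|$ does not depend on $t$. Constants $C$ are independent of $\mu$, except in Section \ref{s:3.3}.

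\section{Normal forms and factorizations}\label{s:2}

We normalize the stripes in Section \ref{s:2.1}, factor the linear part in Section \ref{s:2.2}, and rewrite the energy in Section \ref{s:2.3}.

\subsection{Normal form for the stripes}\label{s:2.1}

For $a>0$, let $P_j(v)=a^jT_j(v/a)$, where $T_j$ is the $j$-th Chebyshev polynomial. Then $P_j(a\cos\theta)=a^j\cos j\theta$, $P_1=v$, $P_3=4v^3-3a^2v$, and
\begin{equation}\label{e:cheb}
2P_iP_j=P_{i+j}+a^{2j}P_{i-j}\quad(i\ge j),\qquad (a^2-v^2)P_j''-vP_j'+j^2P_j=0 .
\end{equation}
The first relation gives $\|P_j\|_r\le(3r)^j$ for $r\ge a$, by induction. From now on, $i$ and $j$ run through the positive odd integers, and $s_j=j^2k^2$.

\begin{Lemma}\label{l:stripes}
There is $r_0>0$ such that for all small $\mu>0$ there exist $a,k>0$ and coefficients $\gamma_j$, with $\gamma_1=1$ and $|\gamma_j|\le r_0^{1-j}$, for which $\Phi=\sum\gamma_jP_j$ satisfies
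\begin{align}
\sum_j\gamma_jm(s_j)P_j(v)&=\Nl(\Phi(v);\mu),\qquad |v|\le r_0/6,\label{e:roll}\\
\sum_j\gamma_j^2a^{2j}s_j\,m'(s_j)&=0.\label{e:stress}
\end{align}
Moreover, $a^2=\frac43\mu+\rmO(\mu^2)$, $k^2=1+\rmO(\mu^2)$, and $m(s_3)\gamma_3=-\frac14+\rmO(\mu)$.
\end{Lemma}

\begin{proof}
Consider $(a^2,k^2)\in[\mu,2\mu]\times[1-\mu,1+\mu]$. By \eqref{e:cheb}, the series $\sum_{l\ge0}c_lP_l$ form a Banach algebra with norm $\sum|c_l|r_0^l$ when $a\le r_0$. For odd $\Phi$, write $\Nl(\Phi;\mu)=\sum\Nl_j(\Phi)P_j$. The numbers $m(s_j)$, $j\ge3$, are bounded below, so the map
\[
\Psi\mapsto\sum_{j\ge3}m(s_j)^{-1}\Nl_j(P_1+\Psi)P_j
\]
has norm $\rmO(\mu r_0+r_0^3)$ and Lipschitz constant $\rmO(\mu+r_0^2)$ on the ball of radius $r_0$. Fix $r_0$ small. For small $\mu$ we obtain a fixed point $\Psi=\sum_{j\ge3}\gamma_jP_j$ whose coefficient sequence depends continuously on $(a,k)$.

Evaluating at $v=a\cos\theta$, where $\Psi=\rmO(a^3)$, and taking Fourier coefficients, we find $\Nl_1=\mu-\frac34a^2+\rmO(\mu^2)$ and $\Nl_3=-\frac14+\rmO(\mu)$. The two remaining equations, $m(k^2)=\Nl_1$ and \eqref{e:stress}, therefore read
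\[
\tfrac34a^2-\mu+\rmO(\mu^2)=0,\qquad m'(k^2)+\rmO(\mu^2)=0,
\]
with continuous left-hand sides. The first has opposite signs on the sides $a^2=\mu,2\mu$ of the rectangle, and the second on the sides $k^2=1\pm\mu$. The Poincar\'e--Miranda theorem gives a solution, and the expansions follow.
\end{proof}

We set $u_\mathrm{p}(\theta)=\Phi(a\cos\theta)$. By \eqref{e:roll}, $u_\mathrm{p}(kn\cdot x+\theta_0)$ solves \eqref{e:main} for every unit vector $n$ and every $\theta_0$.

Let $r\le r_0/6$ be a small number, to be fixed in Proposition \ref{p:energy}. Until then, constants are independent of $r$. We always take $\mu$ so small that $a\le r^2$. For $j_0\in\{3,5\}$ and any fixed $p$,
\begin{equation}\label{e:sum}
\sum_{j\ge j_0}j^p|\gamma_j|\big(\|P_j\|_r+r\|P_j'\|_r+r^2\|P_j''\|_r\big)\le C_p\,r^{j_0}.
\end{equation}
This justifies all summations below. It also shows that $\Phi'=1+\rmO(r^2)$ on $[-r,r]$, so that $u=\Phi(v)$ is a change of variables, uniformly in $\mu$.

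\subsection{Factoring the linear part}\label{s:2.2}

Write $q=|\nabla v|^2$ and $q_0=k^2(a^2-v^2)$, so that $\rho=q-q_0$ in \eqref{e:res}. We work with
\[
\Y=\big\{v\in W^{2,\infty}(\R^2):\ \|v\|_{L^\infty}\le r,\ z\in L^2,\ \rho\in H^1\big\},\qquad
\X=\big\{v\in\Y:\ \|v\|_{W^{2,\infty}}\le r\big\}.
\]
By the differential equation in \eqref{e:cheb},
\begin{equation}\label{e:R}
R_j:=(-\Delta-s_j)P_j(v)=-P_j'(v)z-P_j''(v)\rho .
\end{equation}
Thus each harmonic $P_j(v)$ solves its own Helmholtz equation up to an error in $L^2$. We now divide the symbol by these Helmholtz operators. Let
\[
p_{ij}(s)=m(s_j)+m[s_i,s_j](s-s_j),\qquad M_{ij}(s)=m[s,s_i,s_j].
\]
Both are symmetric in $i,j$. The function $p_{ij}$ is the affine interpolant of $m$ at $s_i$ and $s_j$, and
\[
m(s)=p_{ij}(s)+M_{ij}(s)(s-s_i)(s-s_j).
\]
We also write $M_{ij}$ for the operator $M_{ij}(-\Delta)$.

\begin{Lemma}\label{l:mult}
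There are $c_0,C>0$ such that, for all $s\ge0$, all $i,j$, and all small $\mu$,
\begin{equation}\label{e:mult}
|M_{ij}(s)|\le C,\qquad M_{11}(s)\ge c_0,\qquad \big|m[s,s_j]-s\big|\le Cs_j .
\end{equation}
For $v\in\Y$ and $u=\Phi(v)$ we have, in the sense of distributions,
\begin{align}
\cL P_j(v)&=p_{ij}(-\Delta)P_j(v)+(-\Delta-s_i)M_{ij}R_j,\label{e:fact}\\
\F(v):=\cL u-\Nl(u;\mu)&=\sum_j\gamma_j\,m[-\Delta,s_j]R_j .\label{e:F}
\end{align}
In particular, $\|\F(v)\|_{H^{-2}}\le C(\|z\|+\|\rho\|)$.
\end{Lemma}

\begin{proof}
The polynomial part of $m$ contributes $s+s_j-b$ to $m[s,s_j]$ and $1$ to $M_{ij}$. The corresponding divided differences of $\widehat\K$ are uniformly bounded. For $s\ge\frac14$ this follows from the bounds on its derivatives, and for $s<\frac14$ from its boundedness and $s_i,s_j\ge\frac12$.

For $s$ in a small fixed neighborhood of $1$, we have $M_{11}(s)\ge\frac14m''(1)$ by the mean value theorem. Outside of this neighborhood, $m(s)\ge(1+s)^2/C$, whereas $|p_{11}(s)|\le C\mu^2(1+s)$. This proves \eqref{e:mult}.

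The Fourier transform gives \eqref{e:fact} with $P_j(v)$ replaced by $\zeta_tP_j(v)\in H^2$, and with $R_j$ replaced by
\[
\zeta_tR_j-2\nabla\zeta_t\cdot\nabla P_j(v)-(\Delta\zeta_t)P_j(v).
\]
The last two terms are bounded in $L^2$ and supported in $|x|\ge t$. The whole expression therefore converges weakly to $R_j$ as $t\to\infty$, and \eqref{e:fact} follows.

The right-hand side of \eqref{e:fact} equals $m(s_j)P_j(v)+m[-\Delta,s_j]R_j$. Summing over $j$ and using \eqref{e:roll} yields \eqref{e:F}. The final estimate follows from \eqref{e:sum}, \eqref{e:R}, and \eqref{e:mult}.
\end{proof}

\subsection{Null Lagrangians and the renormalized energy}\label{s:2.3}

The factorization splits the energy into two parts. The multipliers contribute
\[
\mathcal{Q}(v)=\tfrac12\sum_{i,j}\gamma_i\gamma_j\langle M_{ij}R_i,R_j\rangle ,
\]
which is already quadratic in the residuals. The interpolants contribute the first-order local density
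\begin{equation}\label{e:Lambda}
\Lambda(v)=\tfrac12\sum_{i,j}\gamma_i\gamma_j\Big(p_{ij}(0)P_i(v)P_j(v)+m[s_i,s_j]\,\nabla P_i(v)\cdot\nabla P_j(v)\Big)+W(\Phi(v)).
\end{equation}
It has the form $\Lambda=B(v)q+V(v)$, where $B$ and $V$ are even and analytic in $|v|\le r$, and
\[
B=\tfrac12\sum_{i,j}\gamma_i\gamma_jm[s_i,s_j]P_i'P_j' .
\]
Our aim is to show that $\Lambda$, too, is quadratic in the residuals, up to a constant and a divergence.

\begin{Lemma}\label{l:ode}
There exist a constant $e$, an odd power series $g$, and an even power series $\chi$ such that, for $|v|\le r$,
\begin{equation}\label{e:ode}
V-Bq_0=e,\qquad 3k^2vg-q_0g'=B,\qquad q_0\chi'-4k^2v\chi=2g,
\end{equation}
and
\begin{equation}\label{e:lead}
g'=-\tfrac3{32}+\rmO(r^2),\qquad \chi=\tfrac3{64}+\rmO(r^2),\qquad |g|+|\chi'|=\rmO(r).
\end{equation}
\end{Lemma}

\begin{proof}
\textbf{Step 1: first integral.}
The Euler--Lagrange expression of \eqref{e:Lambda} is
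\[
\sum_{i,j}\gamma_i\gamma_jP_i'(v)\,p_{ij}(-\Delta)P_j(v)-\Nl(\Phi(v);\mu)\Phi'(v).
\]
Since $p_{ij}(s_j)=m(s_j)$, it vanishes at $v=a\cos kx_1$ by \eqref{e:roll}. Hence the first integral $V-Bq$ is constant along this solution, on which $q=q_0$. So $V-Bq_0$ is constant on $[-a,a]$, and on $[-r,r]$ by analyticity.

By orthogonality of the harmonics, the mean of $Bq_0$ along $v=a\cos kx_1$ is $\frac14\sum\gamma_j^2a^{2j}s_jm'(s_j)$. It vanishes by \eqref{e:stress}.

\textbf{Step 2: the equation for $g$.}
Lemma \ref{l:stripes} gives $m'(k^2)=\rmO(\mu^2)$ and $\gamma_3m[s_1,s_3]=-\frac1{32}+\rmO(\mu)$. With \eqref{e:sum} and $a\le r^2$, we obtain
\[
\|B+\tfrac38v^2\|_r=\rmO(r^4).
\]
We first solve $3k^2vg-q_0g'+\kappa=B$ with an unknown constant $\kappa$. The operator acting on $g$ maps
\[
v^l\mapsto k^2(l+3)v^{l+1}-k^2a^2l\,v^{l-1}.
\]
Give pairs $(g,\kappa)$, with $g$ odd, the norm $k^2\sum(l+3)|g_l|r^{l+1}+|\kappa|$. Without the term containing $a^2$, the left-hand side is an isometry onto the even series with norm $\|\cdot\|_r$. The omitted term has operator norm at most $a^2/r^2\le r^2$. A Neumann series gives a solution $g=-\frac3{32}v+\tilde g$ with $\sum(l+3)|\tilde g_l|r^{l+1}=\rmO(r^4)$.

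Along $v=a\cos kx_1$ we have $q_0(3k^2vg-q_0g')=-\partial_1\big(g(v)(\partial_1v)^3\big)$, which has mean zero. By Step 1, $\kappa q_0$ has mean zero as well, so $\kappa=0$.

\textbf{Step 3: the equation for $\chi$.}
Here the operator maps $v^l\mapsto-k^2(l+4)v^{l+1}+k^2a^2l\,v^{l-1}$, from even to odd series. The same argument, with $\|2g+\frac3{16}v\|_r=\rmO(r^3)$, gives $\chi=\frac3{64}+\tilde\chi$ with $\sum(l+4)|\tilde\chi_l|r^{l+1}=\rmO(r^3)$. The bounds on $\tilde g$ and $\tilde\chi$ imply \eqref{e:lead}.
\end{proof}

We next introduce the vector field
\begin{equation}\label{e:sigma}
\sigma=(\Delta v)\nabla v-D^2v\,\nabla v=z\nabla v-\tfrac12\nabla\rho
\end{equation}
and the density
\begin{equation}\label{e:J}
J(v)=-g'\rho^2-3g\rho z-\big(2\chi\nabla\rho+\chi'\rho\nabla v\big)\cdot\big(z\nabla v-\tfrac12\nabla\rho\big),
\end{equation}
where $g$, $\chi$, and their derivatives are evaluated at $v$.

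\begin{Lemma}\label{l:null}
For $v\in\Y$ we have, in the sense of distributions,
\[
\Lambda(v)=e+J(v)+\dv\big(g\,(\rho-2q_0)\nabla v+\chi q\,\sigma\big).
\]
\end{Lemma}

\begin{proof}
The identity is local, so by mollification we may assume that $v$ is smooth. By \eqref{e:ode}, $\Lambda-e=B(\rho+2q_0)$. Using $\Delta v=z-k^2v$, $\nabla q_0=-2k^2v\nabla v$, and $\nabla\rho\cdot\nabla v=2qz-2\sigma\cdot\nabla v$, we compute
\begin{align*}
\dv\big(g(\rho-2q_0)\nabla v\big)
&=g'(\rho-2q_0)q+g(\rho-2q_0)(z-k^2v)+g\big(2qz-2\sigma\cdot\nabla v+4k^2vq\big)\\
&=(3k^2vg-q_0g')(\rho+2q_0)+g'\rho^2+3g\rho z-2g\,\sigma\cdot\nabla v .
\end{align*}
In the plane, $\sigma$ is the cofactor matrix of $D^2v$ applied to $\nabla v$. Hence $\dv\sigma=2\det D^2v$ and $\nabla q\cdot\sigma=2q\det D^2v=q\dv\sigma$. It follows that
\begin{align*}
\dv(\chi q\sigma)&=\chi'q\,\sigma\cdot\nabla v+2\chi\nabla q\cdot\sigma\\
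&=(q_0\chi'-4k^2v\chi)\,\sigma\cdot\nabla v+\big(\chi'\rho\nabla v+2\chi\nabla\rho\big)\cdot\sigma .
\end{align*}
Add the two identities and use \eqref{e:ode} and \eqref{e:sigma}.
\end{proof}

We define the \emph{renormalized energy} on $\Y$ by
\[
\E(v)=\mathcal{Q}(v)+\int_{\R^2}J(v)\,\rmd x .
\]

\begin{Proposition}\label{p:energy}
For $r$ small and fixed, and all sufficiently small $\mu$, the following hold.
\begin{enumerate}
\item For $v\in\X$, we have $C^{-1}\E(v)\le\|z\|^2+\|\rho\|_{H^1}^2\le C\E(v)$.
\item If $v_l\in\X$ has bounded energy and $v_l\to v$ in $C^1_\mathrm{loc}$, then $v\in\X$ and $\E(v)\le\liminf\E(v_l)$.
\item Let $v\in\Y$ and $\tilde v\in W^{2,\infty}$, with $|\tilde v|\le r$ and $\tilde v-v\in H^2$. Then $\tilde v\in\Y$ and
\[
\E(\tilde v)-\E(v)=I\big(\Phi(v);\Phi(\tilde v)-\Phi(v)\big).
\]
\end{enumerate}
\end{Proposition}

The right-hand side in (iii) is defined by \eqref{e:incr}, since $\F(v)\in H^{-2}$.

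\begin{proof}
(i) We have $R_1=-z$, and $\sum_{j\ge3}|\gamma_j|\|R_j\|\le Cr(\|z\|+\|\rho\|)$ by \eqref{e:sum}. Together with \eqref{e:mult} and \eqref{e:lead}, this gives
\[
\E(v)=\tfrac12\langle M_{11}z,z\rangle+\tfrac3{32}\|\rho\|^2+\tfrac3{64}\|\nabla\rho\|^2+\rmO(r)\big(\|z\|^2+\|\rho\|_{H^1}^2\big).
\]
Since $c_0\le M_{11}\le C$, we can fix $r$ so that (i) holds. We also choose $r$ so small that $|W''|\le1$ on $\Phi([-r,r])$.

(ii) Formulas \eqref{e:R} and \eqref{e:J} express the energy as $\E(v)=\langle\mathcal{B}_vw,w\rangle$ with $w=(z,\rho,\nabla\rho)$. Here $\mathcal{B}_v$ is a bounded self-adjoint operator on $L^2(\R^2,\R^4)$, composed of the fixed multipliers $M_{ij}$ and of multiplications by continuous functions of $(v,\nabla v)$. The estimate in (i) does not use any relation between the components of $w$, so $\mathcal{B}_v\ge0$.

By (i), $w_l\rightharpoonup w$ in $L^2$, and thus $v\in\X$. By dominated convergence, $\mathcal{B}_{v_l}\to\mathcal{B}_v$ strongly. Therefore
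\[
\langle\mathcal{B}_{v_l}w_l,w_l\rangle\ge2\langle\mathcal{B}_{v_l}w,w_l\rangle-\langle\mathcal{B}_{v_l}w,w\rangle\to\langle\mathcal{B}_vw,w\rangle .
\]

(iii) From \eqref{e:res} and the $W^{2,\infty}$-bounds,
\begin{equation}\label{e:lip}
\|\tilde z-z\|+\|\tilde\rho-\rho\|_{H^1}+\|\Phi(\tilde v)-\Phi(v)\|_{H^2}\le C'\|\tilde v-v\|_{H^2},
\end{equation}
where $C'$ depends on those bounds. So $\tilde v\in\Y$.

Suppose first that $\tilde v-v$ has compact support. Then the increment \eqref{e:incr} equals
\[
\tfrac12\sum_{i,j}\gamma_i\gamma_j\big\langle\cL\big(P_j(\tilde v)+P_j(v)\big),P_i(\tilde v)-P_i(v)\big\rangle+\int\big(W(\Phi(\tilde v))-W(\Phi(v))\big).
\]
Insert \eqref{e:fact}. By symmetry in $i$ and $j$, the terms containing $M_{ij}$ add up to $\mathcal{Q}(\tilde v)-\mathcal{Q}(v)$, and the others to $\int(\Lambda(\tilde v)-\Lambda(v))$. By Lemma \ref{l:null}, this integral equals $\int(J(\tilde v)-J(v))$.

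In the general case, apply this to $v+\zeta_t(\tilde v-v)$. As $t\to\infty$, these functions remain bounded in $W^{2,\infty}$, and their difference from $\tilde v$ tends to zero in $H^2$ and in $C^1(\R^2)$. By \eqref{e:lip}, both sides of the identity converge.
\end{proof}

\section{Minimization, preconditioning, and far-field asymptotics}\label{s:3}

We minimize $\E$ among configurations with odd charge in Section \ref{s:3.1}. In Section \ref{s:3.2} we show that the bound $\|v\|_{W^{2,\infty}}\le r$ is not active. Section \ref{s:3.3} identifies the far field and completes the proof.

\subsection{Minimization with a topological constraint}\label{s:3.1}

Consider the set of stripes seen through a unit disc,
\[
\M=\big\{y\mapsto a\cos(kn\cdot y+\theta):\ n\in S^1,\ \theta\in\R/2\pi\Z\big\}\subset L^2(\D_1(0)).
\]
The parameterization is an immersion which identifies $(n,\theta)$ with $(-n,-\theta)$ and with no other point. So $\M$ is an embedded Klein bottle, and we denote its points by $[n,\theta]$.

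Letting $\theta$ range over $\R/4\pi\Z$, with the same identification, defines a double cover of $\M$. We call a loop in $\M$ \emph{odd} if its lift to this cover is not closed. Parity is a homomorphism from $H_1(\M)$ to $\Z/2\Z$. If a loop is represented by a closed curve $(n,\theta)$ in $S^1\times\R/2\pi\Z$, it is odd precisely when $\theta$ has odd degree.

\begin{Lemma}\label{l:rigid}
Fix $\mu$. A function $v\in W^{2,\infty}$ with $z=\rho=0$ on a disc is of the form $a\cos(kn\cdot x+\theta_0)$ there. Moreover, for each $\eta>0$ there is $\eta'>0$ such that, for $v\in\X$ and $x\in\R^2$,
\[
\int_{\D_1(x)}(z^2+\rho^2)\le\eta'\quad\Longrightarrow\quad\operatorname{dist}\big(v(x+\cdot),\M\big)\le\eta .
\]
\end{Lemma}

\begin{proof}
If $z=\rho=0$, then $v$ is analytic, $|v|\le a$, and $v\not\equiv\pm a$. On a small disc where $|v|<a$, write $v=a\cos\theta$. Then $\rho=0$ gives $|\nabla\theta|=k$, after which $z=0$ gives $\Delta\theta=0$. Hence $|D^2\theta|^2=\frac12\Delta|\nabla\theta|^2=0$, and the first claim follows by analytic continuation. The second follows by contradiction, since $\X$ is precompact in $C^1$ on the closed unit disc.
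\end{proof}

Choose $\eta$ such that the nearest-point projection $\pi$ onto $\M$ is smooth on the $2\eta$-neighborhood of $\M$. We call $x$ \emph{regular} for $v$ if $\operatorname{dist}(v(x+\cdot),\M)\le\eta$, and at regular points we set
\[
\Pi_v(x)=\pi\big(v(x+\cdot)\big).
\]
For $v\in\X$, Lemma \ref{l:rigid} shows that this distance tends to zero as $|x|\to\infty$. The restrictions of $\Pi_v$ to large circles are therefore defined and homotopic. Let $\A$ be the set of $v\in\X$ for which they are odd. If $v\in\A$, $\tilde v\in\X$, and $\tilde v-v\to0$ at infinity, then $\tilde v\in\A$, because uniformly close loops are homotopic.

\begin{Lemma}\label{l:trial}
The set $\A$ is not empty, and $\inf_\A\E\le C\mu^{5/4}$.
\end{Lemma}

\begin{proof}
Let $\tau=(X^2+Y^4)^{1/4}$. Let $A(X,Y)$ be a smooth complex function with
\[
A=\frac{X+\rmi Y\tau}{|X+\rmi Y\tau|}\qquad\text{for }\tau\ge1 .
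\]
This expression has degree one around the origin and is invariant under $(X,Y)\mapsto(\lambda^2X,\lambda Y)$. Hence $|\partial_X^l\partial_Y^{l'}A|\le C_{l,l'}(1+\tau)^{-2l-l'}$. Set
\[
v(x)=a\,\mathrm{Re}\big(A(ax_1,\sqrt a\,x_2)\,\rme^{\rmi kx_1}\big).
\]
Then $\|v\|_{W^{2,\infty}}\le Ca\le r$, and
\begin{align*}
z&=a^2\,\mathrm{Re}\big((2\rmi kA_X+A_{YY}+aA_{XX})\rme^{\rmi kx_1}\big),\\
\rho&=k^2a^2(|A|^2-1)+2a^3\,\mathrm{Re}(\rmi kA\rme^{\rmi kx_1})\,\mathrm{Re}(A_X\rme^{\rmi kx_1})
+a^4\big(\mathrm{Re}(A_X\rme^{\rmi kx_1})\big)^2+a^3\big(\mathrm{Re}(A_Y\rme^{\rmi kx_1})\big)^2 .
\end{align*}
Thus $|z|+|\rho|+|\nabla\rho|\le Ca^2(1+\tau)^{-2}$. The area of $\{\tau\le t\}$ is proportional to $t^3$, so $(1+\tau)^{-4}$ is integrable. Since $\rmd x=a^{-3/2}\rmd X\rmd Y$, we obtain $v\in\X$ and $\E(v)\le Ca^{5/2}$.

On large circles, $\Pi_v$ is uniformly close to the loop $[(1,0),\,kx_1+\arg A]$, which is odd.
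\end{proof}

\begin{Proposition}\label{p:min}
The infimum of $\E$ over $\A$ is attained.
\end{Proposition}

\begin{proof}
Let $v_l$ be a minimizing sequence. Take a maximal family of disjoint unit discs centered at points that are not regular for $v_l$. By Lemma \ref{l:rigid} and Proposition \ref{p:energy}(i), the number of discs is bounded independently of $l$. The doubled discs cover all points that are not regular.

Pass to a subsequence along which the number of discs is constant, and the distance between any two centers either stays bounded or tends to infinity. Grouping the centers accordingly, we find a radius $t_*$ and points $y_l^1,\dots,y_l^N$, whose mutual distances diverge, such that all points outside of $\bigcup_p\D_{t_*}(y_l^p)$ are regular.

In the complement of these discs, a large circle is homologous to the sum of their boundaries. Hence $\Pi_{v_l}$ is odd on at least one of the boundaries. After a translation and a further extraction, this boundary is the circle $|x|=t_*$, and $v_l\to v$ in $C^1_\mathrm{loc}$.

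All points with $|x|\ge t_*$ are regular for $v$, since the other discs escape to infinity and regularity is a closed condition. Also, $\Pi_{v_l}\to\Pi_v$ uniformly on $|x|=t_*$. So $\Pi_v$ is odd on this circle and on all larger ones. By Proposition \ref{p:energy}(ii), $v$ belongs to $\A$ and is a minimizer.
\end{proof}

\subsection{Preconditioning and existence of a solution}\label{s:3.2}

\begin{Proposition}\label{p:sol}
Let $\mu$ be small and let $v$ minimize $\E$ over $\A$. Then $u=\Phi(v)$ solves \eqref{e:main}, and $\|u\|_{C^2}\le C\mu^{5/16}$. All derivatives of $u$ and $v$ are bounded, and $z\in H^1$.
\end{Proposition}

\begin{proof}
Lemma \ref{l:trial} gives $\|z\|+\|\rho\|\le C\mu^{5/8}$. Since $|\nabla v|^2+k^2v^2=k^2a^2+\rho$, the $W^{1,4}$-norm of $v$ on any unit disc is at most $C\mu^{5/16}$. Therefore $\|u\|_{L^\infty}\le C\mu^{5/16}$.

The symbol $m+1$ is comparable to $(1+s)^2$. We use it as a preconditioner and set
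\[
\varphi=-(\cL+1)^{-1}\F(v),\qquad \tilde u=u+\varphi .
\]
By Lemma \ref{l:mult}, $\|\varphi\|_{H^2}\le C\mu^{5/8}$, so $\|\tilde u\|_{L^\infty}\le C\mu^{5/16}$. Moreover,
\[
\Delta^2\tilde u+b\Delta\tilde u=u+\Nl(u;\mu)-(c+1)\tilde u-\K*\tilde u .
\]
The right-hand side is bounded by $C\mu^{5/16}$. Interior $W^{4,p}$-estimates on unit discs yield $\|\tilde u\|_{C^3}\le C\mu^{5/16}$.

For small $\mu$, the function $\tilde v=\Phi^{-1}(\tilde u)$ thus satisfies $\|\tilde v\|_{W^{2,\infty}}\le r$. In addition, $\tilde v-v$ lies in $H^2$ and hence tends to zero at infinity. So $\tilde v\in\A$. By minimality, Proposition \ref{p:energy}(iii), and $|W''|\le1$,
\[
0\le\E(\tilde v)-\E(v)\le-\langle(\cL+1)\varphi,\varphi\rangle+\tfrac12\langle\cL\varphi,\varphi\rangle+\tfrac12\|\varphi\|^2=-\tfrac12\langle(\cL+1)\varphi,\varphi\rangle .
\]
We conclude that $\varphi=0$, that is, $\F(v)=0$ and $u=\tilde u$. Bounds on higher derivatives follow by bootstrapping.

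Finally, \eqref{e:F} and the last estimate in \eqref{e:mult} show that $\Delta\sum\gamma_jR_j\in L^2$. Therefore
\[
\Phi'(v)z+\Phi''(v)\rho=-\sum_j\gamma_jR_j\in H^2 .
\]
Since $\rho\in H^1$ and $\Phi'\ge\frac12$, we find $z\in H^1$.
\end{proof}

\subsection{Far-field orientation and existence of dislocations}\label{s:3.3}

We now fix $\mu$ and a minimizer $v$, and allow constants to depend on both.

Any sequence of translates $v(x_l+\cdot)$ with $|x_l|\to\infty$ has a subsequence that converges in $C^\infty_\mathrm{loc}$. By Lemma \ref{l:rigid}, the limit has the form $a\cos(kn_0\cdot y+\theta_0)$. Along this subsequence, $\Pi_v(x_l+x)\to[n_0,\theta_0+kn_0\cdot x]$ in $C^1_\mathrm{loc}$. Writing $\Pi_v=[n,\theta]$ locally, we conclude that
\begin{equation}\label{e:far}
\big\|v(x+\cdot)-\Pi_v(x)\big\|_{C^2(\D_1(0))}\to0,\qquad \nabla\theta(x)-kn(x)\to0,\qquad\text{as }|x|\to\infty .
\end{equation}
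It remains to show that the stripes can be oriented consistently and that their direction converges. To this end, consider the symmetric tensor
\[
G=\nabla v\otimes\nabla v-v\,D^2v .
\]
By \eqref{e:far}, $G-k^2a^2\,n\otimes n\to0$ at infinity. Direct differentiation gives
\begin{equation}\label{e:G}
\tr G=k^2a^2+\rho-vz,\qquad \dv G=2z\nabla v-\nabla(vz),\qquad |G\nabla^\perp v|=|v|\,|\sigma| .
\end{equation}
We use the operators $\partial=\frac12(\partial_1-\rmi\partial_2)$ and $\bar\partial=\frac12(\partial_1+\rmi\partial_2)$.

\begin{Lemma}\label{l:dir}
There is a smooth function $\alpha:\R^2\to\R$, with $\nabla\alpha\in L^2$ and $\nabla\alpha\to0$ at infinity, such that $\nu=(\cos\alpha,\sin\alpha)$ satisfies $\nu\otimes\nu-n\otimes n\to0$ at infinity. Moreover, $\omega=\rme^{\rmi\alpha}$ satisfies
\begin{equation}\label{e:ent}
\tfrac13\partial(\omega^3)+\bar\partial\omega=f+\dv F,\qquad\text{with }f\in L^1\cap L^2,\quad F\in L^2 .
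\end{equation}
\end{Lemma}

\begin{proof}
The function $H=G_{11}-G_{22}+2\rmi G_{12}$ is bounded, and
\[
\partial H=(\dv G)_1+\rmi(\dv G)_2-\bar\partial\tr G .
\]
This lies in $L^2$ by \eqref{e:G}, because $z,\rho\in H^1$. Hence $\|\nabla(\zeta_tH)\|=2\|\partial(\zeta_tH)\|$ is bounded uniformly in $t$. We obtain $\nabla H\in L^2$, and so $\nabla G\in L^2$.

Outside of a large disc, $G$ has simple eigenvalues $\lambda_1\to k^2a^2$ and $\lambda_2\to0$, and $|H|=\lambda_1-\lambda_2$. If $H/|H|$ had nonzero degree on large circles, we would have $\int_{|x|=t}|\nabla(H/|H|)|^2\ge2\pi/t$ for all large $t$, contradicting $\nabla H\in L^2$. Therefore $H=|H|\rme^{2\rmi\alpha}$ there, with a real-valued smooth function $\alpha$, and $\nu$ is an eigenvector for $\lambda_1$. We extend $\alpha$ smoothly to the plane. Its gradient is square integrable and uniformly continuous, so it tends to zero.

By \eqref{e:sigma} and \eqref{e:G}, $G\nabla^\perp v\in L^2$. Decomposing along the eigenvectors, we see that $\nu^\perp\cdot\nabla v\in L^2$, and that $\lambda_2|\nabla v|$ is square integrable near infinity. On each distant unit square $Q$, the integral $\int_Q|\nabla v|^2$ is bounded below by \eqref{e:far}. Poincar\'e's inequality then gives
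\[
\int_Q\lambda_2^2\le C\int_Q\big(|\nabla\lambda_2|^2+\lambda_2^2|\nabla v|^2\big).
\]
So $\lambda_2$ is square integrable near infinity. By the formula for the trace, the same holds for $\lambda_1-k^2a^2$. We have shown that $S:=G-k^2a^2\,\nu\otimes\nu\in L^2$.

Since $\nu^\perp\cdot\dv(\nu\otimes\nu)=\nu\cdot\nabla\alpha$, equation \eqref{e:G} yields
\[
k^2a^2\,\nu\cdot\nabla\alpha=2z\,(\nu^\perp\cdot\nabla v)-\nu^\perp\cdot\dv\big(S+vz\,\mathrm{Id}\big).
\]
Multiply by $\rmi\omega^2$. On the left, $\nu\cdot\nabla=\omega\partial+\bar\omega\bar\partial$ gives $\rmi\omega^2\,\nu\cdot\nabla\alpha=\frac13\partial(\omega^3)+\bar\partial\omega$. On the right, move $\omega^2\nu^\perp$ inside the divergence. What remains are products of two functions in $L^2\cap L^\infty$. This proves \eqref{e:ent}.
\end{proof}

\begin{Lemma}\label{l:conv}
The function $\omega(x)$ has a limit as $|x|\to\infty$.
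\end{Lemma}

\begin{proof}
For $h\in\R^2$, let $D_1=\omega(\cdot+h)-\omega$ and $D_3=\frac13\big(\omega^3(\cdot+h)-\omega^3\big)$. Both have $L^2$-norm at most $C|h|$. Since $|\omega|=1$, we have $|D_3|=|D_1|\,\big|1-\frac13|D_1|^2\big|$ and $|D_1|\le2$. Therefore
\begin{equation}\label{e:quartic}
|D_1|^2-|D_3|^2\ge\tfrac29|D_1|^4 .
\end{equation}
The symbols of $\partial$ and $\bar\partial$ both have modulus $|\xi|/2$. Taking differences in \eqref{e:ent}, we find
\[
\big||\widehat D_1|-|\widehat D_3|\big|\le2\,|\rme^{\rmi h\cdot\xi}-1|\,\big(|\xi|^{-1}|\widehat f|+|\widehat F|\big).
\]
For $|h|\ge1$, the right-hand side has $L^2$-norm at most $C|h|^{1/2}$. To see this, use $\widehat F\in L^2$, together with $\widehat f\in L^2$ on $|\xi|\ge1$, and with $\widehat f\in L^\infty$ and $|\rme^{\rmi h\cdot\xi}-1|\le2(|h||\xi|)^{1/2}$ on $|\xi|\le1$. Plancherel's theorem gives $\|D_1\|^2-\|D_3\|^2\le C|h|^{3/2}$. By \eqref{e:quartic},
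\[
\|\omega(\cdot+h)-\omega\|_{L^4}\le C(1+|h|)^{3/8},
\]
the case $|h|\le1$ being immediate.

Let $\omega_t(x)$ be the mean of $\omega$ over $\D_t(x)$. For $t\ge1$, H\"older's inequality gives
\[
|\omega_{2t}(x)-\omega_t(x)|\le Ct^{-1/2}\sup_{|h|\le3t}\|\omega(\cdot+h)-\omega\|_{L^4}\le Ct^{-1/8}.
\]
So $\omega_{2^l}$ converges uniformly on $\R^2$ as $l\to\infty$. The limit is a constant $\omega_\infty$, since $|\nabla\omega_t|\le C/t$. For each fixed $t$, the difference $\omega-\omega_t$ tends to zero at infinity, because $\nabla\alpha$ does. Hence $\omega(x)\to\omega_\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main}]
Take $k$ and $u_\mathrm{p}$ from Lemma \ref{l:stripes}, and let $u_*=\Phi(v)$, where $v$ is the minimizer from Proposition \ref{p:min}. By Proposition \ref{p:sol}, $u_*$ is a smooth solution with the stated bound.

By Lemma \ref{l:dir}, for large $|x|$ the point $\Pi_v(x)$ has a unique representative $(n,\theta)$ with $n\cdot\nu>0$. This defines a smooth phase $\theta$ with values in $\R/2\pi\Z$. Its degree on large circles is odd, since $v\in\A$. By Lemma \ref{l:conv}, $n(x)$ converges as $|x|\to\infty$, and after rotating the solution we may assume that the limit is $(1,0)$. The far-field statements now follow from \eqref{e:far}, upon applying $\Phi$.

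Finally, choose $r_1>0$, independent of $\mu$, such that $\|\Phi^{-1}(u_*+\varphi)\|_{W^{2,\infty}}\le r$ whenever $\|\varphi\|_{C^2}\le r_1$. For compactly supported $\varphi$ of this size, $\Phi^{-1}(u_*+\varphi)\in\A$. Proposition \ref{p:energy}(iii) then gives $I(u_*;\varphi)\ge0$. Replacing $\varphi$ by $\epsilon\varphi$ and letting $\epsilon\to0$, we find that the self-adjoint operator $\cL-\partial_u\Nl(u_*;\mu)$, with domain $H^4$, is nonnegative.
\end{proof}

\section{Applications}\label{s:app}

\paragraph{Swift--Hohenberg and phase-field crystal equations.}
For \eqref{e:sh} we have $M_{ij}\equiv1$ and $\gamma_3=-\frac1{256}+\rmO(\mu)$. Condition \eqref{e:stress} becomes
\[
k=1-\frac{\mu^2}{1024}+\rmO(\mu^3).
\]
Theorem \ref{t:main} provides a spectrally stable dislocation for $u_t=-(1+\Delta)^2u+\mu u-u^3$. The same function is an equilibrium of the phase-field crystal equation $u_t=\Delta\big((1+\Delta)^2u-\mu u+u^3\big)$. Extended trivially in $x_3$, it is a straight edge dislocation in a three-dimensional lamellar phase.

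\paragraph{Algebraically decaying coupling.}
Take $\cL u=(1+\Delta)^2(u+\mathcal{G}*u)$ with $\mathcal{G}=\epsilon(1+|x|^2)^{-3}$ and $|\epsilon|<2/\pi$. Then $\K=(1+\Delta)^2\mathcal{G}$ has finite second moments, and $m=(1-s)^2(1+\widehat{\mathcal{G}})$ with $|\widehat{\mathcal{G}}|<1$. Hypothesis (L) holds, although for $\epsilon\ne0$ the kernel is not exponentially localized.

\paragraph{Neural fields.}
Consider $u_t=-u+(1+\mu)\,w*\tanh u$ with $\widehat w=\big(1+\kappa(1-|\xi|^2)^2\big)^{-1}$ and $\kappa>0$, a kernel of the type used in \cite{LT}. Bounded equilibria solve
\[
\kappa(1+\Delta)^2u=(1+\mu)\tanh u-u,
\]
and conversely. After scaling $u$ and $\mu$, Hypotheses (L) and (N) hold, so the model has stationary dislocations for all small $\mu>0$.

\section{Discussion}\label{s:d}

The construction needs no solution of an amplitude equation and no linear theory around the defect. In return, it says little about the core.

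\paragraph{Unit charge.}
Parity is additive over clusters of defects, which is what made the minimization compact. Prescribing $d=1$ would require ruling out a splitting into distant defects with charges such as $3$ and $-2$. We expect such splittings to cost more energy but have not proved it.

\paragraph{Core structure.}
The trial function of Lemma \ref{l:trial} has amplitude of order $\mu^{1/2}$ and a core of size $\mu^{-1/2}\times\mu^{-1/4}$. We expect minimizers to share these scales and to be described by the Newell--Whitehead--Segel equation \cite{CH}. The exponent $5/16$ in Theorem \ref{t:main} comes from the energy bound alone and is presumably not optimal.

\paragraph{Tail expansions.}
We showed that the local wave vector converges, but gave no pointwise rate. It would be interesting to prove that the phase approaches the self-similar profile of \cite{MN,BM}.

\paragraph{Moving defects and stability.}
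Dislocations in stripes with other wavenumbers should travel \cite{SZ,PZM}. Such solutions, and those of non-variational systems, are beyond the reach of our minimization. Nonlinear asymptotic stability of $u_*$ is also open, since one cannot expect a spectral gap.

\end{document}
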